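\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\lb}[1]{\langle#1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Nonconvex translators as singularity models]{Nonconvex translating solitons as singularity models of embedded mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53E10}
\keywords{translators, type II singularities, self-shrinkers, entropy, stability}

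\begin{abstract}
We construct closed embedded mean curvature flows whose first singularity is of type II and is modeled on a nonconvex translating soliton. The examples lie in $\R^{2p+3}$ for every large $p$. The translators are $L$-stable and have finite entropy, and their mean curvature changes sign. The examples come from a general theorem, which attaches a type II singularity to any closed self-shrinker satisfying a spectral condition and a regularity condition. The regularity condition is automatic for flows in $\R^{n+1}$ with $n\le 6$.
\end{abstract}

\maketitle

\section{Introduction}

Write points of $\R^{n+1}=\R^n\times\R$ as $(x,z)$ and let $\E=(0,1)$. A hypersurface $\Sigma^n\subset\R^{n+1}$ with unit normal $\mathbf n$ and mean curvature $H=\mathrm{div}_\Sigma\mathbf n$ is a \textit{translator} if
\[
H=-\lb{\E,\mathbf n}.
\]
Equivalently, $\Sigma+t\E$ is a mean curvature flow (``MCF'').

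Much of the interest in translators comes from type II singularities, those at which $(T-t)\max|A|^2$ is unbounded. In the settings that are understood, the translators that model them are convex. For mean convex flows this is due to Huisken and Sinestrari \cite{HS} and White \cite{W1}. Near a cylindrical singularity of multiplicity one it is a recent theorem of Bamler and Lai \cite{BL}. For closed embedded surfaces in $\R^3$, the multiplicity one theorem of Bamler and Kleiner \cite{BK} and the uniqueness theorem of Hershkovits \cite{He} leave the bowl soliton as the only nonflat possibility. The bowl does occur, in the degenerate neckpinches of Angenent and Vel\'azquez \cite{AV}. The other classical type II singularities, those of Vel\'azquez \cite{V}, are modeled on static minimal hypersurfaces.

There are nevertheless many nonconvex translators; see \cite{DPW} for entire graphs. Guang \cite{G}, in his study of the entropy and $L$-stability of translators, showed that the bowl has the entropy of the sphere $\mathbf S^{n-1}$. This reflects the fact that its blow-down is $\mathbf S^{n-1}\times\R$. Answering a question of Ilmanen, Sun and Wang \cite{SW} showed that any closed embedded self-shrinker can take the place of the sphere. To our knowledge, it has remained open whether a nonconvex, nonminimal translator can arise from a singularity of a closed embedded flow. We show that it can.

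\begin{theorem}\label{main}
For every sufficiently large integer $p$, there are a smooth MCF $\{M_t\}_{t_0\le t<0}$ of closed connected embedded hypersurfaces in $\R^{2p+3}$ and a complete properly embedded translator $\Sigma$ with the following properties.
\begin{itemize}
\item[(1)] As $t\to0$, $M_t$ shrinks to the origin and $|t|^{3/4}\max_{M_t}|A|$ has a positive finite limit. In particular, the singularity is of type II.
\item[(2)] For suitable points $P_t$, the hypersurfaces $\frac14|t|^{-3/4}(M_t-P_t)$ converge to $\Sigma$ smoothly and with multiplicity one. Every blow-up limit at points of maximal curvature is $\Sigma$, up to a rigid motion and a dilation.
\item[(3)] $\Sigma$ is $L$-stable and has finite entropy, and its mean curvature changes sign. Its blow-down is $S\times\R$, where $S$ is a self-shrinker diffeomorphic to $\mathbf S^1\times\mathbf S^p\times\mathbf S^p$.
\end{itemize}
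\end{theorem}

\vspace{2mm}
The first part of the paper is a general construction. Let $S\subset\R^n$, $n\geq 2$, be a closed connected embedded self-shrinker, so that $H_S=\frac12\lb{x,\nu}$ for the outer normal $\nu$. Its stability operator
\[
L_S=\Delta-\tfrac12\lb{x,\nabla\cdot}+|A_S|^2+\tfrac12
\]
satisfies $L_SH_S=H_S$; see \cite{CM}.

\begin{definition}
Let $G\subset O(n)$ be a compact group preserving $S$. We call $S$ \textit{nonresonant} if, on $G$-invariant functions, the kernel of $L_S-1$ is spanned by $H_S$ and the kernel of $L_S-j$ is trivial for $j=2,3,\dots$.
\end{definition}

A nonresonant shrinker determines a distinguished asymptotic expansion for a translating end. The hypersurfaces that minimize weighted area and have this expansion will be called \textit{canonical minimizers}; see Definition \ref{canon}. They always exist, and they are smooth when $n\le6$.

\begin{theorem}\label{general}
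Let $S\subset\R^n$ be nonresonant. Suppose that $n\le6$ or, more generally, that its canonical minimizers are smooth. Then there are a closed connected embedded MCF in $\R^{n+1}$ and a complete properly embedded $L$-stable translator $\Sigma$ satisfying (1) and (2) of Theorem \ref{main}. The tangent flow at the singularity and the blow-down of $\Sigma$ are both $S\times\R$ with multiplicity one, and the entropy of $\Sigma$ is $\lambda(\Sigma)=\lambda(S)$. Unless $S$ is a round sphere, the mean curvature of $\Sigma$ changes sign.
\end{theorem}

For the sphere, this gives a degenerate singularity with one of the rates found in \cite{AV}. For any other $S$, the operator $L_S$ has eigenvalues greater than one. Each cross-section of the flow is then unstable, and errors are amplified by a large power of the scale before the tip arrives. We therefore solve the equation to very high order and trap the flow with a barrier that needs no information about the tip. The tip, whose shape is not explicit, is then controlled through its minimizing property. The remaining finitely many unstable directions are removed by the topological shooting method of \cite{AV,V}, which has also been used to prescribe noncylindrical tangent flows; see, e.g., \cite{LZ}.

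\vspace{2mm}
In the last part, we verify the hypotheses for one family of shrinkers. Shrinkers with this symmetry and topology were first constructed by McGrath \cite{Mc}. Theorem \ref{main} follows from Theorem \ref{general} and the next result.

\begin{theorem}\label{example}
For every large $p$, there is a nonresonant self-shrinker $S\subset\R^{2p+2}$, diffeomorphic to $\mathbf S^1\times\mathbf S^p\times\mathbf S^p$, whose canonical minimizers are smooth.
\end{theorem}

\begin{remark}
The numerical computations in \cite{Be} indicate that the Angenent torus is nonresonant. If so, Theorem \ref{general} gives an example already in $\R^4$. We have not proved this spectral statement, and nothing below relies on numerics.
\end{remark}

\section{Background and Preliminaries}
This section fixes notation and proves the differential inequality behind all of our barriers.

\subsection{Notation and conventions}
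All sets, hypersurfaces and functions that we construct are $G$-invariant. Orthogonality on $S$ refers to the weight $\ee^{-|x|^2/4}$.

Translators are the critical points of $\mathcal F(\Sigma)=\int_\Sigma\ee^z$; see \cite{I}. As in \cite{G}, we write $\cL=\Delta+\lb{\E,\nabla\cdot}$ and $L=\cL+|A|^2$. We say that $\Sigma$ is $L$-stable if $-\int wLw\,\ee^z\ge0$ for all compactly supported $w$.

For a function $F$ on $\R^{n+1}$ and a hyperplane $\Pi$, set
\[
\cL_\Pi F=\tr_\Pi\nabla^2F+\partial_zF.
\]
On a translator, $\cL F=\cL_{T\Sigma}F$. We use the following maximum principle \cite{W2}. If $\cL_\Pi F\ge c>0$ on the tangent planes of an $\mathcal F$-stationary varifold near a point of its support, then the restriction of $F$ to the support has no local maximum at that point. This applies in particular to $z$ and to $|x|^2-z$. For the standard existence, compactness and regularity theory of minimizing boundaries, see \cite{Ma}.

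\subsection{Tubes over a shrinker}
Given $r(z,t)>0$ and a small function $u(q,z,t)$, $q\in S$, put $X=\sqrt r\,(q+u\nu)$. We call $\Gamma_t=\{(X,z)\}$ the \textit{tube} defined by $(r,u)$. Let $N$, $H_X$ and $\nabla^X$ be the normal, mean curvature and gradient of the slice $X(\cdot,z,t)\subset\R^n$, and let $V=\lb{X_z,N}$. The normal of $\Gamma_t$ is $(N,-V)/\sqrt{1+V^2}$. Taking its divergence, we find that the normal velocity of $\Gamma_t$ plus its mean curvature is $-\cR/\sqrt{r(1+V^2)}$, where
\begin{equation}\label{res}
\cR=\sqrt r\,\Big(-\lb{X_t,N}-H_X+\frac{V_z-\lb{X_z,\nabla^XV}}{1+V^2}\Big).
\end{equation}
Thus $\Gamma_t$ is a MCF exactly when $\cR=0$.

Introduce the scale invariant quantities
\[
\cT=-r\partial_t,\qquad \cY=\sqrt r\,\partial_z,\qquad \alpha=-r_t-1,\qquad\beta=r_z/\sqrt r.
\]
Then $-\sqrt rX_t=\frac{1+\alpha}2(q+u\nu)+(\cT u)\nu$ and $X_z=\frac\beta2(q+u\nu)+(\cY u)\nu$. Hence $\cR$ is a smooth function of $q,\alpha,\beta,\cY\beta,\cT u$ and the derivatives of $u$ of order at most two with respect to $\nabla^S$ and $\cY$. Its Taylor expansion is
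\begin{equation}\label{lin}
\cR=(\cT+\cY^2+L_S)u+(\alpha+\cY\beta)H_S+\text{terms of degree at least two}.
\end{equation}
The expression is unchanged under $(\beta,\cY)\mapsto(-\beta,-\cY)$.

\subsection{A distance inequality}
Fix a small $d_0>0$ depending on $S$. Where $x/\sqrt r=q+d\,\nu(q)$ with $|d|<4d_0$, set
\[
f=d-u(q,z,t),\qquad \Psi=\chi(f^2).
\]
Here $\chi$ is smooth and nondecreasing, $\chi(s)=s$ for $s\le d_0^2$, and $\chi$ is a constant less than $1$ for $s\ge4d_0^2$. We extend $\Psi$ by this constant to all other $x$. The next lemma is a version of the familiar inequality for the squared distance to a MCF; cf.\ \cite{AS}.

\begin{lemma}\label{dist}
Suppose that $\alpha,\beta,u$ and their derivatives of order at most three with respect to $\nabla^S,\cT,\cY$ are bounded by $d_0$. There is $C_0=C_0(S)$ such that, for every hyperplane $\Pi$,
\[
r\big(\partial_t\Psi-\tr_\Pi\nabla^2\Psi\big)\le C_0\Big(\Psi+\sup_q\cR^2\Big).
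\]
\end{lemma}
\begin{proof}
We have $|\nabla f|^2\ge c/r$ and $|\nabla f|^2+|\nabla^2f|+|f_t|\le C/r$. This proves the claim where $|f|\ge d_0$.

Let $m=\nabla f/|\nabla f|$. The function $r(f_t-\Delta f+\nabla^2f(m,m))$ is $O(|\cR|)$ on $\{f=0\}$, and its derivative in $d$ is bounded. It is therefore $O(|\cR|+|f|)$. One of the unit normals of $\Pi$ lies within $C\sqrt r\,|\nabla^\Pi f|$ of $m$, so
\[
r\,|f_t-\tr_\Pi\nabla^2f|\le C\big(|\cR|+|f|+\sqrt r\,|\nabla^\Pi f|\big).
\]
Since $(\partial_t-\tr_\Pi\nabla^2)f^2=2f(f_t-\tr_\Pi\nabla^2f)-2|\nabla^\Pi f|^2$, Young's inequality gives the claim where $|f|\le d_0$.
\end{proof}

\section{The canonical translator}
In this section and the next two, $S$ is nonresonant. We construct the translator $\Sigma$ and prove a Liouville theorem for flows near it.

\subsection{The canonical end}
We write $D=r\partial_r$.

\begin{lemma}\label{formal}
There are unique formal series
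\[
u=\sum_{j\ge1}u^j(q)\,r^{-j},\qquad r'=1+\sum_{j\ge1}c_jr^{-j},\qquad u^j\perp H_S,
\]
for which the translating tube with $r=r(z-t)$ formally satisfies $\cR=0$.
\end{lemma}
\begin{proof}
Here $\alpha=r'-1$, $\beta=r'/\sqrt r$, $\cT=r'D$ and $\cY=\beta D$. By the symmetry of \eqref{lin}, every term containing $\beta$ or $\cY$ carries an additional positive integer power of $1/r$. So the coefficient of $r^{-j}$ in $\cR$ is $(L_S-j)u^j+c_jH_S$ plus an expression in earlier coefficients. By nonresonance, $L_S-j$ is invertible on invariant functions orthogonal to $H_S$.
\end{proof}

The condition $u^j\perp H_S$ only fixes the parametrization. Indeed, a change of $r$ changes $u$ to first order by a multiple of $H_S$, so the condition can be arranged in any formal solution by a substitution $r\mapsto r(1+\sum b_jr^{-j})$.

By Borel's lemma, we can fix a hypersurface $\Gamma$, defined for large $r$, that has these series as its asymptotic expansions. Its residual $\cR$ decays faster than every power of $r$, and $r/z\to1$. Let $\Omega_0$ be the union of the domains enclosed by the slices of $\Gamma$.

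\begin{definition}\label{canon}
Let $\Omega$ be a $G$-invariant set whose boundary minimizes $\mathcal F$ under compactly supported changes. We call $\partial\Omega$ a \textit{canonical minimizer} if
\begin{itemize}
\item[(1)] $\partial\Omega\cap\{z\le Z\}$ is compact for every $Z$;
\item[(2)] for every $K$ and all large $z$, the slices of $\Omega$ and $\Omega_0$ at height $z$ differ only within distance $z^{-K}$ of $\Gamma$.
\end{itemize}
\end{definition}

The existence statement below is essentially contained in \cite{SW}. We give a short proof because we need its estimate \eqref{trap}.

\begin{proposition}\label{exist}
The family of canonical minimizers is nonempty and compact in $L^1_{loc}$. Each one is connected. Outside a compact set, it is a smooth graph over $\Gamma$ of a function that decays, with all its derivatives, faster than every power of $z$.
\end{proposition}
\begin{proof}
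Let $K>4C_0$ and $B=(r_K/r)^K$. If $r_K$ is large, then on $\{r\ge r_K\}$ we have $\cR^2\le B$ and $r\cL_\Pi B\le-\frac K2B$. At a point where $\Psi=aB$ with $a\ge1$, Lemma \ref{dist} gives
\[
r\cL_\Pi(\Psi-aB)\ge\big(\tfrac K2-2C_0\big)aB>0.
\]
So on a stationary varifold, $\Psi/B$ has no local maximum with value at least $1$ in $\{r>r_K\}$. Also $\Psi<B$ where $r=r_K$. Since $\Psi/B\to0$ at infinity on a canonical minimizer, every one of them satisfies
\begin{equation}\label{trap}
\Psi\le(r_K/r)^K\qquad\text{for } r\ge r_K.
\end{equation}
The maximum principle for $|x|^2-z$ then bounds $\partial\Omega\cap\{z\le Z\}$ uniformly. These bounds give compactness.

For existence, minimize $\mathcal F$ among sets that agree with $\Omega_0$ outside
\[
Q_j=\{|x|^2-j^2\le z\le j\}.
\]
A union of minimizers is a minimizer, so there is a largest one, $\Omega_j$, and it is $G$-invariant. Both faces of $Q_j$ are strictly mean convex for $\mathcal F$. Hence, for large $j$, $\partial\Omega_j$ meets $\partial Q_j$ only along $\Gamma\cap\{z=j\}$, where $\Psi=0$. The two bounds above therefore hold for $\partial\Omega_j$. At large heights, the region excluded by \eqref{trap} has two components, and both leave $Q_j$. So $\Omega_j$ agrees with $\Omega_0$ on them. A subsequential limit is a canonical minimizer.

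Translates of $\Omega$ along a divergent sequence in $\Gamma$ subconverge to a half-space. De Giorgi's regularity theorem and elliptic estimates now give the statement about the end. Any other component would be compact, which the maximum principle for $z$ forbids.
\end{proof}

Until the end of Section \ref{flow}, we assume that the canonical minimizers are smooth. Let $\Sigma=\partial\Omega$ be one that \textit{maximizes} $\int_\Omega\ee^{-|x|^2-z^2}$.

This $\Sigma$ is $L$-stable, and its blow-down is $S\times\R$. Huisken's monotonicity formula, used as in \cite[Section 4]{G}, shows that $\lambda(\Sigma)$ is the Gaussian area of the blow-down. That area equals $\lambda(S)$ by \cite{CM}. Along the end, $\sqrt r\,H\to H_S$, and $H_S$ changes sign unless $S$ is round \cite{Hu,CM}.

\subsection{A Liouville theorem}
Let $\mathcal X^k$ be the space of invariant functions $w$ on $\Sigma$ with $\ee^{3z/4}w\in C^{k,1/2}$. For small $w\in\mathcal X^2$, let $\mathcal E(w)$ be the integral over $\Sigma$ of the difference between the weighted area elements of the normal graph of $w$ and of $\Sigma$. Since $\Sigma$ is a translator, the integrand is $O(\ee^z(w^2+|\nabla w|^2))$, so the integral converges. Cutting off $w$ and using minimality, we get
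\begin{equation}\label{pos}
\mathcal E(w)\ge0.
\end{equation}

\begin{lemma}\label{isol}
If $w\in\mathcal X^2$ is sufficiently small and its graph is a translator, then $w=0$.
\end{lemma}
\begin{proof}
As $\Sigma$ has bounded geometry, the translator equation defines a real analytic map from a ball in $\mathcal X^2$ to $\mathcal X^0$. Its derivative at $0$ is $L$. Since $\cL z=1$,
\begin{equation}\label{expo}
L\ee^{-3z/4}\le\big(|A|^2-\tfrac3{16}\big)\ee^{-3z/4},
\end{equation}
and $|A|\to0$ at infinity. By the maximum principle and Schauder estimates, $L$ becomes invertible after subtracting a suitable compactly supported potential. Thus $L$ is Fredholm of index zero.

If the kernel is trivial, we are done. Otherwise, note that a kernel element has finite weighted energy. By stability it is a ground state, so it has a sign. The kernel is therefore spanned by one function $\psi>0$. Lyapunov--Schmidt reduction identifies the small solutions with the zeros of an analytic function of one variable. Either $0$ is isolated, or there is a curve of solutions $w_s=s\psi+O(s^2)$, defined for both signs of $s$.

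In the second case, $\mathcal E$ is constant along this curve of critical points, so $\mathcal E(w_s)=0$. Each graph is then a minimizer. Indeed, a compactly supported improvement, followed by cutting off $w_s$ far away, would improve $\Sigma$. So these graphs are canonical minimizers. For one sign of $s$ they enclose more Gaussian volume than $\Sigma$, which is a contradiction.
\end{proof}

Fix $C_S$ such that $|A|^2\le C_S/z$ far out on $\Sigma$, and put $K_1=C_S+2$.

\begin{proposition}\label{liou}
For every $C_1>1$ there is $\delta_1>0$ with the following property. Let $w(\cdot,t)$ be invariant functions on $\Sigma$ such that $\mathrm{graph}\,w(\cdot,t)+t\E$ is a smooth MCF. Suppose that this flow is either ancient or starts from $w=0$. Suppose also that at all times
\[
|w|+|\nabla w|\le\delta_1,\qquad |w|\le C_1z^{-K_1}\ \text{ for }z\ge C_1.
\]
Then $w\equiv0$.
\end{proposition}
\begin{proof}
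By the interior estimates of \cite{EH} and Schauder estimates, the derivatives of $w$ are bounded by a constant times the supremum of $|w|$ on a backward unit neighborhood. So $w$ solves a linear equation $w_t=\tilde Lw$, where the coefficients of $\tilde L-L$ are $O(z^{-K_1})$. By \eqref{expo} and $\cL z=1$, both $\ee^{-3z/4}$ and $z^{1-K_1}$ are strict supersolutions on $\{z\ge Z\}$, for some $Z=Z(C_1)$.

For $\eps>0$, consider the ratio of $|w|$ to $\delta_1\ee^{-3(z-Z)/4}+\eps z^{1-K_1}$. It is at most $1$ on $\{z=Z\}$ and outside a compact set. By the maximum principle, its supremum decreases at a definite exponential rate whenever it exceeds $1$. The ratio is bounded, and it is either ancient or initially zero, so it never exceeds $1$. Letting $\eps\to0$, we find that $w$ and its derivatives are $O(\delta_1\ee^{-3z/4})$.

The graphs move by the gradient flow of $\mathcal F$. The decay just proved justifies the identity
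\[
\frac d{dt}\mathcal E(w)=-\int_{\mathrm{graph}\,w}\big(H+\lb{\E,\mathbf n}\big)^2\ee^z.
\]
In the ancient case, $\mathcal E$ is bounded, so along some sequence $t_j\to-\infty$ the graphs converge to a translator. By Lemma \ref{isol} this translator is $\Sigma$, and by dominated convergence $\mathcal E(w(\cdot,t_j))\to0$. In both cases, then, $\mathcal E$ starts at zero and does not increase. By \eqref{pos} it is constant. Hence $w$ is independent of time, and $w\equiv0$.
\end{proof}

\section{Approximate solutions}
We now construct a tube with $r\approx-t-z^4$ that solves MCF to high order away from its two tips.

\subsection{The formal expansion}
We take $(z,r)$ as independent variables and write $-t=\sigma(z,r)$. In these variables, let $D=r\partial_r$ and $Y=\sqrt r\,\partial_z$. Then
\begin{equation}\label{change}
\alpha=\frac1{\sigma_r}-1,\qquad\beta=-\frac{\sigma_z}{\sqrt r\,\sigma_r},\qquad\cT=\frac D{\sigma_r},\qquad\cY=Y+\beta D.
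\end{equation}
Define
\[
\eta=\frac{(z^2+r)^{3/2}}{\sqrt r},\qquad\varkappa=\frac r{z^2+r},\qquad\text{so that}\quad r=\eta\varkappa^{3/2}.
\]

For $k\ge1$, let $\cA_k$ consist of the finite sums of monomials $z^ar^b(\log r)^l$, with smooth invariant coefficients on $S$, such that $a,l\ge0$ are integers and
\[
a+2b=2k,\qquad b\ge-k/2,\qquad l=0\ \text{ if }\ b=-k/2.
\]
We call $k$ the \textit{order}, and we call a monomial \textit{critical} if $b=-k/2$. Orders add under multiplication. Both $D$ and $Y$ preserve $\cA_k$, and $Y$ raises $b$ by $\frac12$. A monomial is bounded by $\eta^k\varkappa^{b+k/2}|\log r|^l$. Using $r=\eta\varkappa^{3/2}$, we conclude that for $\eta\le\frac12$,
\begin{equation}\label{size}
\text{critical terms are }O(\eta^k),\qquad\text{all others are }O(\eta^{k-1/2}\varkappa^{1/4}).
\end{equation}

\begin{lemma}\label{approx}
For every $J$ there are functions, even in $z$,
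\[
u=\sum_{k=1}^Ju_k,\qquad\sigma=r+z^4+r\sum_{k=1}^Jg_k(z,r)
\]
such that $\alpha,\beta,u=O(\eta^{1/2})$ and $\cR=O(\eta^{J/2})$ for small $\eta$. The same bounds hold for all derivatives with respect to $\nabla^S,\cT,\cY$. Here $u_k\in\cA_k$ is orthogonal to $H_S$. Also $g_k\in\cA_k$, except that $g_2$ may contain a multiple of $z^6r^{-1}\log r$.
\end{lemma}
\begin{proof}
The equation involves $\sigma$ only through
\[
\sigma_r-1=\sum(D+1)g_k,\qquad\frac{\sigma_z}{\sqrt r}=\frac{4z^3}{\sqrt r}+\sum Yg_k.
\]
We have $z^3/\sqrt r\in\cA_1$, and both $D+1$ and $Y$ map $z^6r^{-1}\log r$ into $\cA_2$. Hence, by \eqref{lin} and \eqref{change}, the Taylor expansion of $\cR$ is a sum of elements of the spaces $\cA_k$. Its part of order $k$ vanishes exactly when
\begin{equation}\label{rec}
(D+Y^2+L_S)(u_k-g_kH_S)=F_k,
\end{equation}
where $F_k\in\cA_k$ is even in $z$ and is determined by the earlier steps.

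By evenness, only integer exponents $b$ occur in \eqref{rec}. We solve it in order of increasing $b$. This process ends, because $Y^2$ lowers the degree in $z$. At each step we must solve
\[
(b+L_S)P+P'=F,
\]
where $P$ and $F$ are polynomials in $\log r$. This is always possible. On $\ker(b+L_S)$ we integrate, and on its complement we use a finite Neumann series.

For a critical exponent $b=-k/2$, the right side has no logarithm. By nonresonance, a logarithm appears in $P$ only when $k=2$, and then it multiplies $H_S$. This is the exceptional term of $g_2$. The estimates follow from \eqref{size} and Taylor's theorem.
\end{proof}

\subsection{The tips}
Let $J$ be even and fix a small $\eta_0>0$. For small fixed $z\neq0$, the set $\{r:\eta\le\eta_0\}$ is an interval on which $\sigma_r$ is close to $1$. Its lower endpoint is $r=(1+o(1))z^6/\eta_0^2$. Along the curve of these endpoints, $\sigma=(1+o(1))z^4$, and the derivative of $\sigma$ is $(4+o(1))z^3$.

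Hence, for small $|t|$, the equation $\sigma=-t$ defines $r(z,t)$ on an interval $|z|\le z_*(t)$. Here $z_*=(1+o(1))|t|^{1/4}$, we have $\eta=\eta_0$ at the endpoints, and $|t|$ is comparable to $r+z^4$. Let $\Gamma_t$ be the resulting tube, and put
\[
c=c(t)=\tfrac14|t|^{-3/4},\qquad\hat r=c^2r.
\]
Note that $\eta^2\le C/\hat r$.

Let $\Gamma^J$ be the hypersurface given by the terms $j\le J/2$ in Lemma \ref{formal}, translated vertically so as to be asymptotic to $\Gamma$. We denote its parameter by $\hat r$ as well.

\begin{lemma}\label{tip}
There are points $P_t=-(z_*+O(1/c))\E$, continuous in $t$, such that as $t\to0$ the families $s\mapsto c\,(\Gamma_{t+s/c^2}-P_t)$ converge locally smoothly to $\Gamma^J\cap\{16\hat r\ge\eta_0^{-2}\}+s\E$. In this limit, $\eta^2\to1/(16\hat r)$.
\end{lemma}
\begin{proof}
Where $z<0$ and $\hat r$ is bounded, we have $z=-(1+o(1))|t|^{1/4}$ and $\varkappa\to0$. So $z^6/r\to1/(16\hat r)$, and all noncritical terms tend to zero by \eqref{size}. Thus $u$ and $\sigma_r$ converge to polynomials in $1/\hat r$, and $\sigma_z=-(1+o(1))/c$.

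It follows that a level set of $r$ moves upward with speed $(1+o(1))c$, and that the rescaled height satisfies $d\hat z/d\hat r=\sigma_r+o(1)$. The limit is therefore a tube translating with unit speed, whose residual is $O(\hat r^{-J/4})$. The coefficients do not depend on $J$, so they form a formal translating solution. By uniqueness, it is the one in Lemma \ref{formal}. (In defining $\Gamma^J$ we truncate the series for $dz/dr$.)
\end{proof}

\section{Construction of the flow}\label{flow}
This section proves Theorem \ref{general}. We set up three conditions on a flow and show that only one of them, a finite dimensional one, can fail first.

\subsection{The barrier and the model}
Let $\mathbb L=L_S+\partial_y^2-\frac y2\partial_y$. It acts on the Gaussian $L^2$ space of invariant functions on $S\times\R$ that are even in $y$, and its spectrum is discrete. Fix $K>\max(8C_0,2K_1+1)$ such that $-\Lambda$ is not an eigenvalue, where $\Lambda=K/2$. Fix an even $J>K+1$, and put
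\[
B=(\eta/\eta_0)^K.
\]

We have $r\partial_t\log\eta=(1-3\varkappa)/(2\sigma_r)$, while $\cY\log\eta$ and $\cY^2\log\eta$ are $O(\varkappa^{1/2}+\eta^{1/2})$. So we can fix small $\varkappa_0$ and $\eta_0$ such that $\cR^2\le B$ and, for every $\Pi$,
\begin{equation}\label{super}
r\big(\partial_tB-\tr_\Pi\nabla^2B\big)\ge\tfrac K4B\qquad\text{where }\varkappa\le\varkappa_0,\ \eta\le\eta_0.
\end{equation}
From now on, $\Psi$ is the function associated with $\Gamma_t$.

Next we close up $\Gamma_t$. For $z<0$, replace the part $\hat r\le Z(t)$ by the corresponding compact part of $P_t+c^{-1}\Sigma$, and interpolate between the two graph functions on $Z(t)\le\hat r\le2Z(t)$. Do the same for $z>0$ by reflection, and call the result $\bar M_t$. Put $\rho=(c^{-2}+r)^{1/2}$, where $r$ is extended as a constant beyond $\pm z_*$.

We let the continuous function $Z(t)$ tend to infinity slowly as $t\to0$. Proposition \ref{exist} and Lemma \ref{tip} then show that $\bar M_t$ is closed, connected and embedded, with bounded geometry at scale $\rho$. Rescale the family $\bar M_t$ at a sequence of its points with times tending to $0$. If $c\rho$ stays bounded at these points, we obtain the translating $\Sigma$, up to a reflection and a translation. If $c\rho\to\infty$, we obtain the shrinking $S\times\R$.

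Finally, $\Sigma$ differs from $\Gamma^J$ by $O(\hat r^{-J/2})$ in the coordinate $f$. So, with $\eta_0$ small and $Z$ slow enough, $\Psi\le B/2$ on $\bar M_t\cap\{|z|\le z_*\}$.

\subsection{The three conditions}
Let $\tau=-\log|t|$ and $y=z/\sqrt{|t|}$. On $|y|\le4\ee^{\tau/8}$ we have $\bar M_t=\Gamma_t$, and $\eta$ is comparable to $\ee^{-\tau}(1+|y|)^3$. In this region $|t|^{-1/2}\Gamma_t$ is the graph over $S\times\R$ of a function $\bar U$, which is $O(\ee^{-\tau/4})$ together with its spatial derivatives.

Suppose that $|t|^{-1/2}M_t$ is the graph of $\bar U+W$ in this region. Let $\hat W=\phi(\ee^{-\tau/8}y)W$, where $\phi$ is an even cutoff function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\Pi_+$ be the projection onto the finite dimensional sum of the eigenspaces of $\mathbb L$ with eigenvalue greater than $-\Lambda$. Set
\[
\xi(\tau)=\ee^{\Lambda\tau}\,\Pi_+\hat W.
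\]

By density, $\Pi_+$ has a linear right inverse $\iota$ with values in smooth compactly supported functions. Let $t_0=-\ee^{-\tau_0}$ be close to $0$. For $\xi_0$ in the range of $\Pi_+$ with $|\xi_0|\le\ee^{-\tau_0/16}$, let $M_{t_0}$ be $\bar M_{t_0}$ perturbed by $W=\ee^{-\Lambda\tau_0}\iota(\xi_0)$. Then $\xi(\tau_0)=\xi_0$. Let $M_t$ be the smooth MCF starting from $M_{t_0}$. We consider the following conditions:
\begin{itemize}
\item[(A)] $M_t$ is a normal graph over $\bar M_t$ of a function $v$ with $|v|/\rho+|\nabla v|\le\delta$;
\item[(B)] $\Psi\le B$ on $M_t\cap\{|z|\le z_*(t)\}$;
\item[(C)] $|\xi(\tau)|\le\ee^{-\tau_0/16}$.
\end{itemize}
At time $t_0$, conditions (A) and (B) hold strictly. While (A) holds with $\delta$ small, the flow is locally a graph of bounded slope at scale $\rho$. The interior estimates \cite{EH} and the bounds on the initial data then give
\begin{equation}\label{curv}
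|\nabla^kA|\le C_k\rho^{-k-1}.
\end{equation}
In particular, the flow stays smooth. All constants below are independent of $t_0$ and $\xi_0$.

\begin{lemma}\label{impA}
There is $\delta>0$ with the following property. For every $\delta'>0$ there is $t'<0$ such that, if (A) and (B) hold on $[t_0,t_1]$ and $t_1\ge t'$, then $|v|/\rho+|\nabla v|\le\delta'$ at time $t_1$.
\end{lemma}
\begin{proof}
Suppose not. Then there are flows, times $t_1^j\to0$ and points at which the bound fails. By \eqref{curv}, the rescaled flows at these points subconverge smoothly.

If $c\rho\to\infty$, we rescale by $\rho$. Then $\eta\to0$ locally. By (B), the limit flow coincides with the limit of $\bar M_t$, which is a contradiction.

If $c\rho$ stays bounded, we rescale by $c$ about the tip. The limit is the graph of a function $w$ over the translating $\Sigma$. It is either ancient or starts from $\Sigma$. By (B) and Lemma \ref{tip},
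\[
|w|\le C_1z^{(1-K)/2}\le C_1z^{-K_1}\qquad\text{for }z\ge C_1,
\]
where $C_1$ does not depend on $\delta$. Together with (A), this gives $|w|+|\nabla w|\le\delta_1$ if $\delta$ is small. Proposition \ref{liou} implies $w\equiv0$, which is again a contradiction.
\end{proof}

\begin{lemma}\label{impB}
Suppose that $|t_0|$ is small and that (A), (B) and (C) hold on $[t_0,t_1]$. Then (B) holds strictly. Moreover, $\frac d{d\tau}|\xi|>0$ whenever equality holds in (C).
\end{lemma}
\begin{proof}
By (B), we have $|W|\le C\ee^{-\Lambda\tau}(1+|y|)^{3\Lambda}$. In the unscaled variables, the difference of the two graph functions solves a linear parabolic equation. At scale $\sqrt{|t|}$, its coefficients are uniformly smooth by \eqref{curv}, and its inhomogeneous term is $O(\eta^{J/2})$. Schauder estimates therefore give the same bound for $\nabla W$ and $\nabla^2W$ on $|y|\le2\ee^{\tau/8}$.

The linear part of the rescaled graph equation is $\partial_\tau-\mathbb L$, and the nonlinear part does not involve $y$ explicitly. Hence
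\[
|(\partial_\tau-\mathbb L)W|\le C\ee^{-\tau/4}\big(|W|+|\nabla W|+|\nabla^2W|\big)+C\eta^{J/2}.
\]
The cutoff errors are supported in $|y|\ge\ee^{\tau/8}$, so in the Gaussian norm
\[
\|(\partial_\tau-\mathbb L)\hat W\|\le C\ee^{-(\Lambda+1/8)\tau}.
\]

Let $\gamma>0$ be the distance from $-\Lambda$ to the spectrum of $\mathbb L$. Applying $\Pi_+$ gives $\frac d{d\tau}|\xi|\ge\gamma|\xi|-C\ee^{-\tau/8}$, which proves the second claim. On the complement of the range of $\Pi_+$ we have $\mathbb L+\Lambda\le-\gamma$. Together with (C), this yields $\|\hat W\|\le C\ee^{-\tau_0/16}\ee^{-\Lambda\tau}$.

On the set $\{\varkappa\ge\varkappa_0\}$, the variable $y$ is bounded. Local parabolic estimates there give
\[
\Psi\le C\ee^{-\tau_0/8}\ee^{-K\tau}<B.
\]
At $|z|=z_*$ we have $\Psi<1=B$. At any other point of $M_t$ with $\Psi=B$ and $t>t_0$, Lemma \ref{dist} and \eqref{super} would give
\[
r\Big(\frac{d}{dt}-\Delta_{M_t}\Big)(\Psi-B)\le\big(2C_0-\tfrac K4\big)B<0.
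\]
This is impossible, since $\Psi-B\le0$ up to that time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take $|t_0|$ so small that Lemma \ref{impB} applies, and that Lemma \ref{impA} applies with $\delta'=\delta/2$. Then, as long as (C) holds, the flow is smooth and (A) and (B) hold strictly.

Suppose that for every $\xi_0$, equality in (C) is reached at a finite first time $\tau_*(\xi_0)$. The crossing is transversal by Lemma \ref{impB}, so $\tau_*$ is continuous. Then $\xi_0\mapsto\xi(\tau_*(\xi_0))$ is a retraction of a closed ball onto its boundary, which is impossible. Hence, for some $\xi_0$, all three conditions hold on $[t_0,0)$.

For this flow, Lemma \ref{impA} gives $\sup(|v|/\rho+|\nabla v|)\to0$ as $t\to0$. By \eqref{curv}, $M_t$ has the same smooth rescaled limits as $\bar M_t$. So it shrinks to the origin, its tangent flow is $S\times\R$, and $c\,(M_t-P_t)\to\Sigma$. Since $|A|\le C/\rho$, the maximum of $|A|$ is attained where $c\rho$ is bounded. Therefore $c^{-1}\max_{M_t}|A|\to\max_\Sigma|A|$, and (1) and (2) follow. The remaining properties of $\Sigma$ were established after Proposition \ref{exist}.
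\end{proof}

\section{A nonresonant self-shrinker}
It remains to prove Theorem \ref{example}. Write $\R^{2p+2}=\R^{p+1}\times\R^{p+1}$, and let $R_1,R_2$ be the norms of the two components. Let $G$ be generated by $O(p+1)\times O(p+1)$ and the exchange of the factors. Put $\eps=(2p)^{-1/2}$.

We describe convex curves in a plane with coordinates $s=(s_1,s_2)$ by support functions $h(\theta)$ that are symmetric under $\theta\mapsto\frac\pi2-\theta$. With $\nu=(\cos\theta,\sin\theta)$, the position is $s=h\nu+h_\theta\nu_\theta$ and the curvature is $\kappa=1/(h+h_{\theta\theta})$. We write $e=\cos\theta+\sin\theta$.

\subsection{The spectrum}
\begin{lemma}\label{spec}
For large $p$, there is an invariant self-shrinker $S$ with profile $R_i=\eps^{-1}+s_i$, where $s$ traces a convex curve with support function $h_0=1+O(\eps)$. On invariant functions, $L_S$ has exactly two positive eigenvalues. They are simple, and they equal $1$ and
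\[
\mu=2+\tfrac32\eps^2+O(\eps^3).
\]
In particular, $S$ is nonresonant.
\end{lemma}
\begin{proof}
The shrinker equation is $\lb{\nabla\Phi,\nu}-\kappa=0$, where $\Phi=\sum_i(R_i^2/4-p\log R_i)$. The derivatives
\[
\partial_i\Phi=\frac1{2\eps}\Big(1+\eps s_i-\frac1{1+\eps s_i}\Big)=s_i-\frac\eps2s_i^2+\frac{\eps^2}2s_i^3+O(\eps^3)
\]
are analytic in $\eps$. The linearization of the equation is
\[
L_S\varphi=\kappa^2(\varphi+\varphi_{\theta\theta})+\nabla^2\Phi(\nu,\varphi\nu+\varphi_\theta\nu_\theta).
\]
At $\eps=0$, the function $h=1$ is a solution and $L_S=\partial_\theta^2+2$. On symmetric functions, the eigenvalues of this operator are $2,1,-2,\dots$, and all are simple. The implicit function theorem gives $h_0$. For small $\eps$ there are exactly two positive eigenvalues, and the lower one equals $1$ because $L_SH_S=H_S$.

Let $\varphi=1+\eps\dot\varphi+O(\eps^2)$ be the top eigenfunction, normalized to have mean one in $\theta$, and write $h_0=1+\eps\dot h+O(\eps^2)$. Modulo third harmonics, $\cos^3\theta+\sin^3\theta\equiv\frac34e$. To first order, the two equations give
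\[
\dot h_{\theta\theta}+2\dot h\equiv\tfrac38e,\qquad\dot\varphi_{\theta\theta}\equiv\tfrac34e.
\]
Thus $\dot h\equiv\frac38e$ and $\dot\varphi\equiv-\frac34e$.

For any convex curve, $\int(\lb{\nabla\Phi,\nu}-\kappa)\,dl$ equals the integral of $\Delta\Phi$ over the enclosed region, minus $2\pi$. Linearizing this identity, we obtain
\[
(\mu-2)\int\varphi\,dl=\int\Big(-\eps(s_1+s_2)+\tfrac32\eps^2|s|^2+O(\eps^3)\Big)\varphi\,dl.
\]
Now $s_1+s_2=h_0e+(h_0)_\theta e_\theta$, and the first order term of $dl/d\theta$ is a third harmonic. Both $e^2$ and $e_\theta^2$ have mean one. So the mean of $s_1+s_2$ with respect to $\varphi\,dl$ is
\[
\eps\big(\tfrac38+\tfrac38-\tfrac34\big)+O(\eps^2)=O(\eps^2).
\]
Since $|s|^2=1+O(\eps)$, the formula for $\mu$ follows.
\end{proof}

\subsection{The canonical end for large $p$}
Because $\mu$ is close to $2$, the coefficient of $r^{-2}$ in the canonical end is large. Its sign decides whether the profile curve contracts or expands as $z$ decreases.

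Write the slices of the end as $R_i=\sqrt r\,(\eps^{-1}+s_i)$, where $s$ has support function $h(\theta,r)$. Put
\[
r'=1+\eps\vartheta,\qquad\ell=\frac1{4\eps^2r},\qquad h=h_0+\sum_{j\ge1}h_j\ell^j,\qquad\vartheta=\sum_{j\ge1}\vartheta_j\ell^j,
\]
with $h_j\perp H_S$. By the remark after Lemma \ref{formal}, a formal solution of this form describes the canonical end.

\begin{lemma}\label{coef}
As $\eps\to0$, in every $C^k$ norm, we have $h_1=O(1)$ and $\eps^2h_2\to-\frac13$. Moreover, $h_j,\vartheta_j=O(\eps^{-j})$ for every $j$.
\end{lemma}
\begin{proof}
Parametrize the slices by $\theta$. In \eqref{res} we then have
\[
V=\sqrt\ell\,a,\qquad a=(1+\eps\vartheta)\big(e+\eps h+2\eps Dh\big),\qquad\sqrt r\,\lb{X_z,\nabla^XV}=\ell\kappa a_\theta^2.
\]
Therefore
\[
\cR=\frac a{2\eps}-\sum_i\frac{\nu_i}{2\eps(1+\eps s_i)}-\kappa+\frac{2\eps\ell(1+\eps\vartheta)(D-\frac12)a-\ell\kappa a_\theta^2}{1+\ell a^2}.
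\]
This extends smoothly to $\eps=0$. There, using $e^2+e_\theta^2=2$, it becomes
\begin{equation}\label{limit}
\cR^0=Dh+h+\tfrac12\vartheta e-\frac{1+2\ell}{1+\ell e^2}\,\kappa.
\end{equation}

The coefficient of $\ell^j$ in $\cR=0$ gives
\[
(L_S-j)h_j+\vartheta_j\,\eps H_S=F_j,
\]
where $\eps H_S\to e/2$. Here $F_j$ is a polynomial, with coefficients continuous at $\eps=0$, in the earlier $h_i,\vartheta_i$ and their derivatives. In each monomial the indices add up to at most $j$. For $j\ne2$, the left side is uniformly invertible. So $h_1$ and $\vartheta_1$ converge as $\eps\to0$, and $F_2$ converges to some $F_2^0$.

To find the mean of $F_2^0$, let $\mathsf A$ be the area enclosed by the curve, and integrate \eqref{limit} with respect to arclength:
\[
\int\cR^0\,dl=(D+2)\mathsf A-2\pi\sqrt{1+2\ell}.
\]
Apply this to the limiting series truncated after $j=1$, for which $\cR^0=-F_2^0\ell^2+O(\ell^3)$. Since $(D+2)\ell^2=0$, comparing coefficients of $\ell^2$ gives $-\int F_2^0\,d\theta=\pi$. So $F_2^0$ has mean $-\frac12$, and $(\mu-2)h_2\to-\frac12$. Lemma \ref{spec} now gives $\eps^2h_2\to-\frac13$. The remaining bounds follow by induction.
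\end{proof}

\subsection{Regularity of the canonical minimizers}
\begin{proof}[Proof of Theorem \ref{example}]
Let $\Sigma$ be a canonical minimizer for the shrinker of Lemma \ref{spec}. Its image in the space of $(R_1,R_2,z)$ minimizes area with weight $(R_1R_2)^p\ee^z$. This space has dimension three, so $\Sigma$ is smooth wherever $R_1R_2>0$. We will show that $R_1R_2>0$ on all of $\Sigma$.

Put $\zeta=\eps/\ell=4\eps^3r$. For an invariant function $F$, the operator $\cL$ on the tangent planes of $\Sigma$ is
\[
\tr_\Pi\nabla^2F+\partial_zF+\sum_i\frac p{R_i}\partial_{R_i}F,
\]
where $\Pi$ is now a $2$-plane in $\R^3$. In the coordinates $(s,r)$,
\begin{equation}\label{drift}
r\Big(\partial_z+\sum_i\frac p{R_i}\partial_{R_i}\Big)=(1+\eps\vartheta)D-\sum_i\Big(\partial_i\Phi+\frac\vartheta2(1+\eps s_i)\Big)\partial_{s_i}.
\end{equation}
When $s$ is bounded and $\zeta$ is bounded below, we also have
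\begin{equation}\label{metric}
\sqrt r\,\nabla s_i=\partial_{R_i}+o(1),\qquad r\nabla^2s_i=o(1),\qquad\sqrt r\,\nabla\log r=o(1)
\end{equation}
as $\eps\to0$, with corresponding bounds for higher derivatives.

\textit{Step 1: large $\zeta$.} Truncate the series for $h$ and $\vartheta$ after $j=J$. By Lemma \ref{coef}, these are polynomials in $1/\zeta$ whose coefficients are bounded independently of $p$. So $\cR=O(\zeta^{-J-1})$ uniformly in $p$.

Let $f$ be the signed distance in the $s$-plane to the resulting curve, and let $\Psi=\chi(f^2)$. By \eqref{drift} and \eqref{metric}, the proof of Lemma \ref{dist} applies in $\R^3$, with the first order part of $\cL$ in place of $-\partial_t$. It gives a constant $C_0$ independent of $p$. Fix $K>\max(4C_0,6)$ and $J>K$. The proof of \eqref{trap} then gives $\Psi\le(\zeta_0/\zeta)^K$ on $\Sigma\cap\{\zeta\ge\zeta_0\}$, with $\zeta_0$ independent of $p$.

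In particular, $|f|\le C\zeta^{-3}$. By Lemma \ref{coef}, on this part of $\Sigma$ and for large $\zeta$,
\[
|s|\le1-\tfrac13\zeta^{-2}+C\zeta^{-3}+o(1).
\]
Fix a large $\zeta_1$. Then, for large $p$, we have $|s|\le2$ on $\Sigma\cap\{\zeta\ge\zeta_1\}$, and
\begin{equation}\label{top}
|s|^2<1-\tfrac12\zeta_1^{-2}\qquad\text{on }\Sigma\cap\{\zeta=\zeta_1\}.
\end{equation}

\textit{Step 2: the end closes up.} Below the level $\zeta=\zeta_1$, define $r$, and hence $s$ and $\zeta$, by $r'=1$. Let
\[
b=\frac1{2\zeta_1},\qquad F=|s|^2-1+\frac b\zeta.
\]
For any $2$-plane $\Pi$, we have $\sum_i|\partial_{R_i}^\Pi|^2\ge1$. So on $\{b/4\le\zeta\le\zeta_1,\ F\le1\}$, for large $p$, \eqref{drift} and \eqref{metric} give
\[
r\cL F\ge2-2|s|^2-\frac b\zeta-o(1)=-2F+\frac b\zeta-o(1)\ge-2F.
\]
Let $\tilde\Psi$ be a nondecreasing $C^2$ function of $F$ that equals $F_+^3$ for $F\le\frac12$ and equals $1$ for $F\ge1$. Then $r\cL\tilde\Psi\ge-C\tilde\Psi$, with $C$ independent of $p$. By \eqref{top}, $\tilde\Psi=0$ on $\Sigma\cap\{\zeta=\zeta_1\}$.

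Let $z_1$ be the height at which $\zeta=b/4$, and let $\tilde B=\ee^{-(z-z_1)/2}$. Then $\cL\tilde B\le-\frac14\tilde B$, while $C/r<\frac14$ for large $p$. The maximum principle for $\tilde\Psi/\tilde B$ gives $\tilde\Psi\le\tilde B$ on $\Sigma\cap\{b/4\le\zeta\le\zeta_1\}$.

For $\zeta\ge b/2$, we have $z-z_1\ge b/(16\eps^3)$. So for large $p$, we get $F<\frac12$ on $\Sigma\cap\{b/2\le\zeta\le\zeta_1\}$. But $F\ge1$ on the level $\zeta=b/2$, so $\Sigma$ misses this level. Being connected, $\Sigma$ lies above it. Thus $|s|\le2$ on all of $\Sigma$, and $R_1R_2>0$ as soon as $\eps<\frac12$.
\end{proof}

\end{document}
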